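\documentclass{amsart}
\usepackage{amssymb}
\usepackage{times}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Her}{Her}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\GL}{GL}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eff}{\mathsf{F}}
\newcommand{\ee}{\mathsf{E}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bfAut}{\mathbf{Aut}}
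\newcommand{\bfIsom}{\mathbf{Isom}}
\newcommand{\qform}[1]{\langle #1 \rangle}

\begin{document}

\title{Albert algebras are classified by their invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An Albert algebra over a field has three cohomological invariants, $f_3$, $f_5$, and $g_3$, and Serre asked whether they determine the algebra. We prove that they do, over every field. We also prove that $f_3$ and $g_3$ determine the algebra up to isotopy. This classifies the groups of type $\eff_4$, and shows that a torsor under such a group has a rational point as soon as it has a zero-cycle of degree 1.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

To an Albert algebra $J$ over a field $F$ one attaches a 3-fold Pfister form $f_3(J)$, a 5-fold Pfister form $f_5(J)$, and a class $g_3(J) \in H^3(F, \ZZ/3(2))$. Serre asked in \cite{Ser95} whether these three invariants determine $J$ up to isomorphism. We show that the answer is yes, with no hypothesis on $F$.

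\subsection*{Why these invariants?}
An octonion algebra is determined by its norm, so a group of type $\mathsf{G}_2$ is determined by one cohomology class. The groups of type $\eff_4$ are the automorphism groups of Albert algebras, and Serre's question asks for the corresponding statement for them. The invariants $f_3$ and $g_3$ are the two primary parts of the Rost invariant. In characteristic $\ne 2, 3$, there are essentially no cohomological invariants besides these and $f_5$, see \cite[Th.~22.5]{GMS} and \cite[Prop.~8.6]{Gar09}. The question is discussed in the survey \cite{Pet19} and is recorded as open in \cite[\S3]{PT26}.

\subsection*{Our contribution}
We prove that two Albert algebras over a field are isomorphic if and only if they have the same $f_3$, $f_5$, and $g_3$, and that they are isotopic if and only if they have the same $f_3$ and $g_3$ (Theorem \ref{main}). It follows that Serre's injectivity question on extensions of coprime degrees has a positive answer for all groups of type $\eff_4$ (Corollary \ref{coprime}). We also obtain a classification of the groups of type $\ee_6$ attached to Albert algebras (Corollary \ref{E6}) and of Albert algebras over certain regular rings (Corollary \ref{rings}).

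The main step concerns two division algebras that contain a common cubic field. We write down one quadratic equation over that field and one cubic equation over $F$, whose solutions produce a common 9-dimensional subalgebra. A degree count gives a solution over an extension of degree $n$ prime to 3 (Proposition \ref{primeto3}). Each solution yields an isomorphism, whose graph is a linear space of solutions of half the ambient dimension. This is enough room to replace $n$ by a number that is at most $n/2$, and so to descend to $F$ (Theorem \ref{marked}).

Although the question is about fields, our answer uses the point of view of Garibaldi, Petersson, and Racine \cite{GPR23}, for whom an Albert algebra over any ring is a flat form of the split one, hence a torsor under a group scheme of type $\eff_4$, and isotopy is the same as isometry of norms. The last fact starts the degree count. Albert algebras over $F[t]$ take us from isotopy to isomorphism, and Albert algebras over a Cohen ring take us from characteristic 0 to characteristic $p$.

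\subsection*{Earlier work}
For reduced algebras the classification goes back to Springer, see \cite[\S5.8]{SV00}. Parimala, Sridharan, and Thakur \cite{PST98} proved it for Tits constructions built on one fixed algebra with involution. We use their result, in the form of Proposition \ref{PST}. Thakur \cite{Tha99} proved the statement about isotopy when the algebra is fixed and the involution is allowed to vary. In unpublished notes, Rost \cite{Ros02} showed that Albert algebras with the same invariants become isomorphic over some extension of degree prime to 3. Proposition \ref{primeto3} is a version of that result, and we prove it independently. All of these works assume that the characteristic is not 2 or 3. Over finitely generated fields of such characteristic, it is shown in \cite{CRR} that a conjecture on good reduction would imply that only finitely many Albert algebras share given invariants.

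\section{Notation}

We follow \cite{GPR23} for Albert algebras over rings; section numbers refer to the arXiv version of May 2022. We write $N$ or $N_J$ for the cubic norm of $J$, $x^\sharp$ for the adjoint, $x \times y := (x+y)^\sharp - x^\sharp - y^\sharp$, and $T(x,y)$ and $T(x) := T(x,1)$ for the traces. The same symbols are used for cubic \'etale algebras. We have
\begin{gather*}
x^{\sharp\sharp} = N(x)x, \qquad 1 \times x = T(x)1 - x, \qquad T(x \times y) = T(x)T(y) - T(x,y), \\
U_x y = T(x,y)x - x^\sharp \times y, \qquad (U_x y)^\sharp = U_{x^\sharp} y^\sharp.
\end{gather*}
In particular, a linear map that preserves $1$ and $\sharp$ is a homomorphism. For invertible $u \in J$, the isotope $J^{(u)}$ is an Albert algebra with identity $u^{-1}$, adjoint $x \mapsto N(u) U_u^{-1} x^\sharp$, norm $N(u)N$, and bilinear trace $T(U_u x, y)$ \cite[\S13]{GPR23}.

For an octonion algebra $C$ with norm $n_C$ and $\Gamma = \qform{\gamma_1, \gamma_2, \gamma_3}$, we write elements of $\Her_3(C, \Gamma)$ as $\sum (\alpha_i \eps_i + \delta_i(c_i))$, with indices mod 3. A \emph{frame} is an ordered triple of orthogonal primitive idempotents, such as $(\eps_1, \eps_2, \eps_3)$. By the coordinatization theorem, every frame in an Albert algebra over a field has this form for some $C$ and $\Gamma$. Over an algebraically closed field, any two frames are conjugate under an automorphism.

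Throughout, $F$ is a field with algebraic closure $\Fb$, and $J_E := J \otimes_F E$. \emph{From Proposition \ref{PST} through the end of \S\ref{iso.sec}, $F$ has characteristic 0.}

\section{Background on invariants}

An Albert $F$-algebra is either \emph{reduced}, i.e., isomorphic to some $\Her_3(C, \Gamma)$, or a \emph{division algebra}, i.e., its norm is anisotropic. In a division algebra, every non-scalar element $x$ generates a cubic field, because $N(t - x)$ has no root in $F$. This field is separable for general $x$, and the algebra becomes reduced over it.

We regard $f_3$ and $f_5$ as isometry classes of quadratic forms. The group $H^3(F, \ZZ/3(2))$ is $H^3(F, \mu_3^{\otimes 2})$ in characteristic $\ne 3$ and Kato's group $H^3_3(F)$ in characteristic 3. All three invariants commute with field extensions and have the following properties.

\begin{enumerate}
\renewcommand{\theenumi}{I\arabic{enumi}}
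\item \label{I.red} For $J = \Her_3(C, \Gamma)$, we have $f_3(J) = n_C$ and $f_5(J) = \qform{1, \gamma_2\gamma_3, \gamma_3\gamma_1, \gamma_1\gamma_2} \otimes n_C$. Reduced Albert algebras are classified up to isotopy by $f_3$ and up to isomorphism by $f_3$ and $f_5$ \cite[Th.~41.8, 41.21]{GPR24}.
\item \label{I.div} For the first Tits construction, $g_3(J(D, \lambda)) = [D] \cup (\lambda)$. We have $g_3(J) \ne 0$ if and only if $J$ is a division algebra \cite{Ros91, PR96, PR97}. Consequently, a division algebra remains one over every finite extension of degree prime to 3.
\item \label{I.isot} Isotopic algebras have the same $f_3$ and the same $g_3$ \cite[Cor.~60]{Pet19}.
\end{enumerate}

In characteristic $\ne 2$, the quadratic form $T_J \colon x \mapsto T(x,x)$ satisfies
\begin{equation} \label{trace.f5}
T_J \perp \qform{2} f_3(J) \cong \qform{1,1,1} \perp \qform{2} f_5(J).
\end{equation}
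This is immediate for reduced algebras, and the general case follows from Springer's theorem on extensions of odd degree \cite{Spr52}.

\subsection*{Albert algebras over rings}
We need the following results from \cite[\S\S7, 9, 15]{GPR23}, which are valid over every commutative ring $R$.

\begin{enumerate}
\renewcommand{\theenumi}{R\arabic{enumi}}
\item \label{R.F4} Being an Albert algebra can be checked after a faithfully flat base change. The group scheme $\bfAut(J)$ is semisimple of type $\eff_4$, and the isomorphism classes of Albert $R$-algebras correspond bijectively, and functorially in $R$, to $H^1(R, \bfAut(J))$ and to the isomorphism classes of groups of type $\eff_4$.
\item \label{R.E6} Two Albert $R$-algebras are isotopic if and only if their norms are isometric. The isometry group $\bfIsom(J)$ of $N_J$ is semisimple and simply connected of type $\ee_6$.
\end{enumerate}

\subsection*{Algebras with a common 9-dimensional subalgebra}
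Let $B$ be an Azumaya algebra of degree 3 over a quadratic \'etale $F$-algebra $K$, with a unitary involution $\tau$. The $\tau$-symmetric elements form a Jordan algebra $H(B, \tau)$, and the algebras so obtained are exactly the $F$-forms of $\Mat_3(\Fb)^+$ \cite[\S37]{KMRT}. The next result is due to Parimala, Sridharan, and Thakur \cite{PST98}. Since we need to control the isomorphism on the subalgebra, we recall how it is proved.

\begin{prop} \label{PST}
Let $J$ and $J'$ be Albert $F$-algebras with the same $f_3$ and $g_3$, and let $H \subset J$ and $H' \subset J'$ be subalgebras that are forms of $\Mat_3(\Fb)^+$. Then every isomorphism $H \to H'$ extends to an isomorphism $J \to J'$.
\end{prop}

\begin{proof}
Use the given isomorphism to identify both $H$ and $H'$ with $H(B, \tau)$. By \cite[Th.~8, 9]{McC70}, these identifications extend to identifications of $J$ and $J'$ with Tits constructions $J(B, \tau, u, \mu)$ and $J(B, \tau, u', \mu')$. Here $u \in H(B, \tau)$ and $\mu \in K^\times$ satisfy $\Nrd(u) = \mu\bar{\mu}$, and similarly for $(u', \mu')$. For $b \in B^\times$, the map $(x_0, x) \mapsto (x_0, xb)$ on $H(B, \tau) \oplus B$ is an isomorphism
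\[
J(B, \tau, bu\tau(b), \mu \Nrd(b)) \to J(B, \tau, u, \mu).
\]
It therefore suffices to move $(u, \mu)$ to $(u', \mu')$ by such elements $b$.

The form $f_3(J)$ is the 3-fold Pfister form of the involution $\sigma \colon x \mapsto u\tau(x)u^{-1}$ \cite[Th.~1.8]{PR95}, and that form determines a unitary involution on $B$ up to conjugacy \cite[19.6]{KMRT}. So we may assume that $u' = \lambda u$ with $\lambda \in F^\times$. Then $b := \mu'/(\lambda\mu) \in K$ satisfies $b\bar{b} = \lambda$, so we may assume that $u' = u$.

Now $\nu := \mu'/\mu$ satisfies $\nu\bar{\nu} = 1$. Over $K$, the two algebras become $J(B, \mu)$ and $J(B, \mu')$, so $[B] \cup (\nu) = 0$. By the Merkurjev--Suslin theorem \cite[Th.~12.2]{MS83}, $\nu$ is a reduced norm from $B$. The reduced norms of $\sigma$-unitary elements are the elements $z/\bar{z}$ for $z \in \Nrd(B^\times)$ \cite[Prop.~6.1]{Mer96}; this is obvious if $K$ is split. Hence there is a $w \in B$ with $wu\tau(w) = u$ and $\Nrd(w) = \nu^2$. The element $b := \nu w^{-1}$ has $bu\tau(b) = u$ and $\Nrd(b) = \nu$, as required.
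\end{proof}

\section{Background on cubic subfields}

Let $L$ be a cubic \'etale $F$-algebra. An \emph{embedding} of $L$ in an Albert algebra $J$ is a linear map that preserves $1$ and $\sharp$. Over $\Fb$, an embedding amounts to a frame. We call $J$ together with an embedding of $L$ an \emph{$L$-marked} algebra, and we usually identify $L$ with its image. Isomorphisms of marked algebras are required to be the identity on $L$.

\subsection*{The Springer form} (References: \cite[Ch.~6]{SV00}, \cite[\S\S36, 38]{KMRT})
Let $J$ be $L$-marked and put $V := L^\perp$, the orthogonal complement with respect to $T$. It is a free $L$-module of rank 8 via $a \cdot v := -a \times v$. For $v \in V$, write
\[
v^\sharp = -q(v) + \beta(v) \quad \text{with $q(v) \in L$ and $\beta(v) \in V$.}
\]
Then $q$ is a nondegenerate quadratic form over $L$, the \emph{Springer form}. We put $q(v,w) := q(v+w) - q(v) - q(w)$. For $a, b \in L$ and $v \in V$, we have
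\begin{gather}
(a+v)^\sharp = \bigl(a^\sharp - q(v)\bigr) + \bigl(\beta(v) - a \cdot v\bigr), \label{S.sharp} \\
N(a+v) = N(a) + N(v) - T(a\,q(v)), \qquad T(v,v) = 2T(q(v)), \label{S.norm} \\
q(\beta(v)) = q(v)^\sharp, \qquad q(v, \beta(v)) = N(v), \label{S.q} \\
\beta(a \cdot v + b \cdot \beta(v)) = \bigl((a\,q(v)) \times b + N(v) b^\sharp\bigr) \cdot v + \bigl(a^\sharp - b^\sharp q(v)\bigr) \cdot \beta(v). \label{S.beta}
\end{gather}
These statements can be checked over $\Fb$, where $L$ is the diagonal of $\Her_3(C)$. There $V = C^3$ with componentwise action of $L$, and for $v = (c_1, c_2, c_3)$,
\[
q(v)_i = n_C(c_i), \qquad \beta(v)_i = \overline{c_{i+1}c_{i+2}}, \qquad N(v) = \Tr_C(c_1c_2c_3).
\]
For \eqref{S.beta}, put $w_i := \beta(v)_i$ and use the identities $\overline{c_2w_3} = n_C(c_2)c_1$, $\overline{w_2c_3} = n_C(c_3)c_1$, and $\overline{w_2w_3} = c_1(c_2c_3)c_1 = N(v)c_1 - n_C(c_1)w_1$.

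For a second $L$-marked algebra $J'$, we use the notation $V'$, $q'$, $\beta'$, $N'$.

\subsection*{The subalgebra generated by one more element}
For $v \in V$, put
\[
d(v) := N(v)^2 - 4N(q(v)) \in F \quad \text{and} \quad H(v) := L + L \cdot v + L \cdot \beta(v).
\]

\begin{eg} \label{mat}
Let $L$ be the diagonal of $\Mat_3(F)^+ \cong \Her_3(F \times F)$, viewed inside the split Albert algebra, and let $v = (v_{ij})$ be a matrix with zero diagonal. Then
\[
q(v) = (v_{23}v_{32},\, v_{31}v_{13},\, v_{12}v_{21}) \quad \text{and} \quad N(v) = v_{12}v_{23}v_{31} + v_{13}v_{32}v_{21},
\]
so $d(v) = (v_{12}v_{23}v_{31} - v_{13}v_{32}v_{21})^2$.
\end{eg}

\begin{lem} \label{nine}
Let $J$ and $J'$ be $L$-marked and let $v \in V$.
\begin{enumerate}
\item \label{nine.1} If $d(v) \ne 0$, then $H(v)$ is a subalgebra and is a form of $\Mat_3(\Fb)^+$. If moreover $v' \in V'$ has $q'(v') = q(v)$ and $N'(v') = N(v)$, then there is an isomorphism $H(v) \to H(v')$ that is the identity on $L$.
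\item \label{nine.2} If $J$ is a division algebra and $v \ne 0$, then $d(v) \ne 0$.
\end{enumerate}
\end{lem}

\begin{proof}
\eqref{nine.1}: By \eqref{S.q}, the Gram determinant of $v$ and $\beta(v)$ is $-d(v)$, so these vectors are linearly independent over $L$. Equations \eqref{S.sharp}, \eqref{S.q}, and \eqref{S.beta} show that $H(v)$ is closed under $\sharp$, and they express $\sharp$ on $H(v)$ in terms of $q(v)$ and $N(v)$ alone. This gives the isomorphism. To identify $H(v)$ over $\Fb$, write $q(v) = (q_1, q_2, q_3)$ and pick a nonzero root $\mu$ of the separable polynomial $t^2 - N(v)t + q_1q_2q_3$. By Example \ref{mat}, we may take
\[
v' = \left( \begin{smallmatrix} 0 & \mu & q_2 \\ q_3/\mu & 0 & 1 \\ 1 & q_1 & 0 \end{smallmatrix} \right),
\]
and $H(v') = \Mat_3(\Fb)^+$ because both have dimension 9.

\eqref{nine.2}: The scalar $c := N(v)/2$ is not zero. If $d(v) = 0$, then $N(q(v)) = c^2$, so $a := c^{-1}q(v)^\sharp$ has $N(a) = c$ and $T(a\,q(v)) = 3c$. By \eqref{S.norm}, $N(a+v) = c + 2c - 3c = 0$, a contradiction.
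\end{proof}

\subsection*{Cubic fields that reduce an algebra}
The following is \cite[Th.~2]{PR84}. In our setting the proof is brief.

\begin{lem} \label{reducing}
Let $J$ be an Albert division algebra and let $M/F$ be a cubic field extension such that $J_M$ is reduced. Then $M$ embeds in an isotope of $J$.
\end{lem}

\begin{proof}
Pick a nonzero $e \in J_M$ with $e^\sharp = 0$, and let $e_1, e_2, e_3 \in J_{\Fb}$ be its images under the three homomorphisms $\sigma_i \colon M \to \Fb$. The formula $\phi(a) := \sum \sigma_i(a) e_i$ defines a nonzero linear map $M \to J$. We have $N(\phi(a)) = cN_M(a)$ for $c := T(e_1 \times e_2, e_3)$, and $c \ne 0$ because $N$ is anisotropic. Replace $J$ by the isotope with identity element $\phi(1)$. Then $N\phi = N_M$, whence $T(e_i) = 1$, and still $e_i^\sharp = 0$. The equations $1 \times e_i = 1 - e_i$ read
\[
e_i \times e_{i+1} + e_i \times e_{i+2} = e_{i+1} + e_{i+2},
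\]
and they imply $e_i \times e_{i+1} = e_{i+2}$. So $\phi$ preserves $\sharp$.
\end{proof}

\begin{cor} \label{values}
If $J$ and $J'$ are Albert division algebras with the same $g_3$, then every cubic subfield of $J$ embeds in an isotope of $J'$, and every value of $N_J$ is a value of $N_{J'}$.
\end{cor}

\begin{proof}
A cubic subfield $M$ of $J$ kills $g_3(J)$, so $J'_M$ is reduced and the lemma applies. Every element of $J$ lies in such an $M$, so its norm is a value of the norm of some isotope of $J'$. That norm is isometric to $N_{J'}$ by \eqref{R.E6}.
\end{proof}

\section{Matching}

From now on, $L$ is a cubic \emph{field} extension of $F$.

\begin{defn}
Two $L$-marked Albert algebras $J$ and $J'$ \emph{match} if the quadratic form $q \perp -q'$ over $L$ is isotropic.
\end{defn}

Matching can always be arranged by passing to an isotope. (Isotopes by elements of $L$ are also used to compare embeddings in \cite{GP16}.) If $J$ is $L$-marked and $\ell \in L^\times$, then $a \mapsto \ell^{-1}a$ is an embedding of $L$ in $J^{(\ell)}$, and we regard $J^{(\ell)}$ as marked in this way.

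\begin{lem} \label{match}
Let $J$ and $J'$ be $L$-marked Albert algebras.
\begin{enumerate}
\item \label{match.1} If $v \in V$ and $v' \in V'$ are anisotropic vectors and $\ell := q'(v')/q(v)$, then $J^{(\ell)}$ and $J'$ match.
\item \label{match.2} If $J$ and $J'$ match and have the same $f_3$, then $q \cong q'$ and $f_5(J) = f_5(J')$.
\end{enumerate}
\end{lem}

In particular, matching is an equivalence relation on $L$-marked algebras with a given $f_3$.

\begin{proof}
\eqref{match.1}: The operator $U_\ell$ acts as $\ell^2$ on $L$ and as $\ell^\sharp$ on $V$. From the formulas for the trace and adjoint of an isotope, we find that the orthogonal complement of $L$ in $J^{(\ell)}$ is $V$, with the same $L$-module structure, and that the Springer form is $\ell^\sharp q$. By \eqref{S.q},
\[
\ell^\sharp q(\beta(v)) = (\ell\, q(v))^\sharp = q'(\beta'(v')) \ne 0.
\]

\eqref{match.2}: Write $L \otimes_F L = L \times \Delta$, where the first projection is multiplication and $\Delta$ is a quadratic \'etale $L$-algebra. Let $e \in J_L$ be the idempotent $(1,0)$. Since $(1-e)^\sharp = e$, we have
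\[
W := U_{1-e}J_L = \Delta \oplus e \cdot (V \otimes_F L) \cong \Delta \oplus V.
\]
By \eqref{S.sharp}, $x^\sharp = s(x)e$ for $x \in W$, where $s \cong N_{\Delta/L} \perp -q$.

The reduced algebra $J_L$ is spanned by elements $y$ such that $y^\sharp = 0$, and for these $(U_{1-e}y)^\sharp = 0$. So $W$ is spanned by zeros of $s$, and one of them has trace 1. It is a primitive idempotent orthogonal to $e$. Thus $e$ belongs to a frame, and we may write $J_L = \Her_3(C, \Gamma)$ with $e = \eps_1$ and $n_C = f_3(J)_L$. In these coordinates, $s$ is $\alpha_2\alpha_3 - \gamma n_C(c_1)$ for $\gamma := \gamma_2\gamma_3$. Therefore
\[
q = N_{\Delta/L} + \qform{\gamma} f_3(J)_L \quad \text{in the Witt ring of $L$.}
\]
The same holds for $q'$, with some $\gamma' \in L^\times$. So the 16-dimensional forms $q \perp -q'$ and $\qform{\gamma, -\gamma'} \otimes f_3(J)_L$ are isometric. The first is isotropic and the second is similar to a Pfister form, so they are hyperbolic and $q \cong q'$. Then $T_J \cong T_{J'}$ by \eqref{S.norm}, and \eqref{trace.f5} gives the last claim.
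\end{proof}

\section{A solution of degree prime to 3}

Let $J$ and $J'$ be $L$-marked. Lemma \ref{nine} leads us to the equations
\begin{equation} \label{system}
q(v) = q'(v') \quad \text{and} \quad N(v) = N'(v')
\end{equation}
in $(v, v') \in V \oplus V'$. Over $F$, these are three quadratic equations and one cubic equation. By a \emph{solution over} an extension $E$ of $F$, we mean a nonzero element of $V_E \oplus V'_E$ that satisfies them.

\begin{prop} \label{primeto3}
If $J$ and $J'$ are $L$-marked Albert division algebras with the same $g_3$, then \eqref{system} has a solution over a finite extension of $F$ of degree prime to 3.
\end{prop}

We use B\'ezout's theorem in the following form, which is provided by the localized top Chern class \cite[Prop.~14.1]{Ful98}. Let $X$ be an integral closed subvariety of dimension $m$ in a projective space over $F$, and let $Z \subseteq X$ be the zero scheme of $m$ forms of degrees $e_1, \ldots, e_m$. Then $Z$, whatever its dimension, supports a zero-cycle of degree $e_1 \cdots e_m \deg X$. An isolated reduced point of $Z$ at which $X$ is smooth has coefficient 1 in this cycle.

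\begin{proof}
Let $K$ be the function field of the 23-dimensional projective space $\PP(V)$ over $F$, and let $w \in V_K$ represent the generic point. As $K/F$ is purely transcendental, $J_K$ and $J'_K$ are division algebras. By Corollary \ref{values}, there is a $w' \in J'_K$ with $N'(w') = N(w)$. Let
\[
X \subseteq \PP(V \oplus J')
\]
be the closure of the image of the $K$-point $[w : w']$. It is an integral $F$-variety of dimension 23, and $N(v) = N'(x')$ holds at each point $[v : x']$ of $X$.

We claim that $\deg X \equiv 1 \bmod 3$. Put $X_0 := X \cap \PP(J')$. The form $N'$ vanishes on $X_0$, so each closed point of $X_0$ has degree divisible by 3 by \eqref{I.div}. The linear projection $X \setminus X_0 \to \PP(V)$ is birational, hence is an isomorphism over a dense open subset of $\PP(V)$. Choose an $F$-point of that subset and 23 linear forms on $V$ that define it. Their zero scheme on $X$ is the disjoint union of a reduced $F$-point, at which $X$ is smooth, and a scheme supported on $X_0$. B\'ezout's theorem gives the claim.

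Now write $x' = a + v'$ with $a \in L$ and $v' \in V'$. Cut $X$ by the three linear equations $a = 0$, the three quadratic equations $q(v) = q'(v')$, and any 17 further linear equations. The zero scheme supports a zero-cycle of degree $8 \deg X$, so it has a closed point of degree prime to 3. That point gives the desired solution.
\end{proof}

\section{Descent and classification up to isotopy}

\begin{thm} \label{marked}
Let $J$ and $J'$ be $L$-marked Albert division algebras with the same $f_3$ and $g_3$. If $J$ and $J'$ match, then they are isomorphic as $L$-marked algebras.
\end{thm}

\begin{proof}
By Proposition \ref{primeto3}, there is an extension $E/F$ of degree $n$ prime to 3 over which \eqref{system} has a solution. Choose $E$ with $n$ minimal. Then $L_E$ is a field, and $J_E$ and $J'_E$ are division algebras. The two components of the solution have the same norm, so both are nonzero. Lemma \ref{nine} and Proposition \ref{PST} provide an isomorphism
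\[
g \colon J_E \to J'_E
\]
of $L_E$-marked algebras. If $n = 1$, we are done. We suppose that $n > 1$ and derive a contradiction.

Write $E = F(\theta)$, let $p \in F[t]$ be the minimal polynomial of $\theta$, and put $m := \lfloor n/2 \rfloor$. The map $g$ restricts to an $L_E$-linear bijection $V_E \to V'_E$ such that $q'g = q$ and $N'g = N$. Define
\[
\Lambda := \{ (v, v') \in (V \oplus V')[t] \mid \deg (v, v') \le m \ \text{and} \ v'(\theta) = g(v(\theta)) \}.
\]
This is the kernel of an $L$-linear map from a space of dimension $16(m+1)$ to the space $V'_E$ of dimension $8n$. So $\dim_L \Lambda \ge 8$ if $n$ is odd and $\dim_L \Lambda \ge 16$ if $n$ is even. For $(v, v') \in \Lambda$, the polynomials
\[
q(v) - q'(v') \in L[t] \quad \text{and} \quad N(v) - N'(v') \in F[t]
\]
vanish at $\theta$, so both are divisible by $p$.

\medskip
\underline{\emph{The quadratic equation}:} We claim that some nonzero $(v, v') \in \Lambda$ has $q(v) = q'(v')$. It suffices to arrange that $q(v) - q'(v')$ has degree less than $n$. This is automatic if $n$ is odd, because then $2m < n$. If $n = 2m$, consider the $L$-linear map $\Lambda \to V \oplus V'$ that takes the coefficient of $t^m$. If it is not injective, use a nonzero element of its kernel. If it is injective, then it is bijective, and we use the preimage of a nonzero isotropic vector of $q \perp -q'$. Such a vector exists because $J$ and $J'$ match. This proves the claim.

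\medskip
\underline{\emph{The cubic equation}:} Among the nonzero $(v, v') \in \Lambda$ with $q(v) = q'(v')$, choose one of least degree $k \le m$. Its leading coefficient satisfies the first equation in \eqref{system}. It does not satisfy the second, because there is no solution over $F$. Therefore $N(v) - N'(v')$ has degree exactly $3k$, and
\[
N(v) - N'(v') = p\,r \quad \text{for some $r \in F[t]$ with} \quad \deg r = 3k - n \le n/2.
\]
As $3k - n$ is prime to 3, $r$ has an irreducible factor $p_1$ whose degree is prime to 3. Note that $\deg p_1 < n$, so $p_1(\theta) \ne 0$. If $(v, v')$ were divisible by $p_1$, then the quotient would belong to $\Lambda$ and satisfy the quadratic equation, contrary to the choice of $k$. So the reduction of $(v, v')$ modulo $p_1$ is nonzero. It is a solution of \eqref{system} over $F[t]/(p_1)$, which contradicts the choice of $n$.
\end{proof}

\begin{rmk}
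This argument is modeled on Springer's proof of his theorem on quadratic forms \cite{Spr52}. For a general cubic form, lifting a zero of degree $n$ in the obvious way leaves a residual polynomial of degree up to $2n - 3$, and the method does not conclude; compare \cite{Cor76}. Here we are free to lift any point on the graph of $g$, and that halves the degree of the lift.
\end{rmk}

\begin{cor} \label{isotopy0}
Over a field of characteristic 0, Albert algebras with the same $f_3$ and $g_3$ are isotopic.
\end{cor}

\begin{proof}
If $g_3 = 0$, this is \eqref{I.red}. Otherwise, let $L$ be a cubic subfield of the first algebra. By \eqref{I.isot}, we may replace either algebra by an isotope. So we may assume that both are $L$-marked (Corollary \ref{values}) and that they match (Lemma \ref{match}\eqref{match.1}). Then the theorem applies.
\end{proof}

\section{Classification up to isomorphism} \label{iso.sec}

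It remains to compare two isotopes that have the same $f_5$. We will realize them as fibers of one Albert algebra over $F[t]$. Put $\cO \subset F(t)$ for the ring of rational functions that are defined at $0$ and $1$.

\subsection*{Albert algebras over the affine line}
Raghunathan and Ramanathan \cite{RR84} proved that, for a connected reductive group over a field of characteristic 0, every torsor over the affine line comes from the base field. By \eqref{R.F4}, every Albert $F[t]$-algebra is therefore obtained by base change from $F$.

\begin{lem} \label{homotopy}
Let $J$ be an Albert $F$-algebra and let $u \in J \otimes \cO$ be invertible. If $(J_{F(t)})^{(u)}$ and $J_{F(t)}$ have the same $f_5$, then $J^{(u(0))} \cong J^{(u(1))}$.
\end{lem}

\begin{proof}
Put $A := (J_{F(t)})^{(u)}$. Choose $h \in F[t]$ with $h(0)h(1) \ne 0$ such that $u$ is an invertible element of $J \otimes F[t, 1/h]$, and let $M_h \subset A$ be the corresponding isotope. It is an Albert algebra over $F[t, 1/h]$.

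Let $p$ be an irreducible factor of $h$ and put $\kappa := F[t]/(p)$. The completion $R_p$ of $F[t]$ at $p$ is isomorphic to $\kappa[[s]]$ as an $F$-algebra. Write $K_p$ for its field of fractions. We claim that $A \otimes K_p = M_p \otimes K_p$ for some Albert $R_p$-algebra $M_p$. If $J_\kappa$ is reduced, then $A \otimes K_p$ and $J \otimes K_p$ are reduced and have the same $f_3$ and $f_5$. They are isomorphic by \eqref{I.red}, and we may take $M_p \cong J \otimes R_p$. If $J_\kappa$ is a division algebra, write $u = s^j u_0$, where $u_0 \in J \otimes R_p$ is nonzero modulo $s$. Then $N(u_0)$ is a unit. Multiplying $u$ by a scalar does not change the isomorphism class of the isotope, so we may take $M_p \cong (J \otimes R_p)^{(u_0)}$.

Let $M$ be the set of elements of $M_h$ that lie in $M_p$ for every $p \mid h$. It is an $F[t]$-lattice in $A$ with $M[1/h] = M_h$ and $M \otimes R_p = M_p$. It contains the identity of $A$ and is closed under the $U$-operator. Because $F[t, 1/h] \times \prod_{p \mid h} R_p$ is faithfully flat over $F[t]$, $M$ is an Albert $F[t]$-algebra by \eqref{R.F4}. So it comes from $F$, and its fibers at $0$ and $1$ are isomorphic.
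\end{proof}

\subsection*{Joining two embeddings}
We will obtain the element $u$ from a family of embeddings.

\begin{lem} \label{join}
Let $\iota_0$ and $\iota_1$ be embeddings of $L$ in an Albert $F$-algebra $A$. Then there is an embedding $\iota \colon L \otimes \cO \to A \otimes \cO$ such that, for $j = 0, 1$, the specialization $(A, \iota(j))$ matches $(A, \iota_j)$.
\end{lem}

\begin{proof}
Recall that the $F$-points of a connected linear algebraic group are Zariski dense. Mark $A$ using $\iota_0$ and fix a generator $\theta$ of $L$.

For $g \in \bfAut(A)$, let $v_g$ be the component of $g\iota_1(\theta)$ in $\iota_0(L)^\perp$. The function $g \mapsto d(v_g)$ is not identically zero. Indeed, over $\Fb$ we may place ourselves in Example \ref{mat} and, because frames are conjugate, choose $g$ so that $g\iota_1(\theta)$ is the companion matrix of the minimal polynomial of $\theta$. Then $d(v_g) = N(\theta)^2 \ne 0$. So, after replacing $\iota_1$ by a conjugate over $F$, Lemma \ref{nine} gives a form $H \subset A$ of $\Mat_3(\Fb)^+$ that contains the images of both embeddings.

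Let $Y$ be the variety of embeddings of $L$ in $H$. It is homogeneous under the identity component $\bfG$ of $\bfAut(H)$, and over $\Fb$ it is the quotient of $\GL_3$ by the diagonal torus. We claim that $Y$ is rational over $F$.

Let $e \in L \otimes_F L$ be the idempotent from the proof of Lemma \ref{match} and put $e_0 := \iota_0(e) \in H_L$. The equation $x^\sharp = 0$ defines a smooth quadric surface $Q$ in $\PP(U_{1-e_0}H_L)$ over $L$. The rational map $Y_L \dashrightarrow Q$ given by $\phi \mapsto [U_{1-e_0}\phi(e)]$ corresponds to a rational map
\[
\pi \colon Y \dashrightarrow R_{L/F}(Q)
\]
to the Weil restriction. We check over $\Fb$ that $\pi$ is birational. There, $\pi$ sends the class of $g \in \GL_3$ to the three matrices, each taken up to a scalar, obtained by deleting row $i$ and column $i$ from $g\eps_ig^{-1}$. That is, it records the ratio $c_i$ of the two off-diagonal entries in column $i$ of $g$ and the ratio $s_i$ of the two off-diagonal entries in row $i$ of $g^{-1}$. A general class has a unique representative
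\[
g = \begin{pmatrix} z_1 & c_2 & 1 \\ 1 & z_2 & c_3 \\ c_1 & 1 & z_3 \end{pmatrix}, \quad \text{for which} \quad s_i = \frac{c_{i+1}c_{i+2} - z_{i+1}}{1 - c_{i+1}z_{i+2}}.
\]
So the $z_i$ satisfy the linear system
\[
z_{i+1} - s_ic_{i+1}z_{i+2} = c_{i+1}c_{i+2} - s_i \quad (i = 1, 2, 3).
\]
Its determinant is $1 - s_1s_2s_3c_1c_2c_3$, which is not identically zero because it equals 1 when the $c_i$ vanish. Hence the $z_i$ are rational functions of the $c_i$ and $s_i$, and $\pi$ is birational. The set $Y(F) \supseteq \bfG(F)\iota_0$ is dense, so $Q$ has an $L$-point and is rational over $L$. This proves the claim.

Choose a dense open $Y^\circ \subseteq Y$ that is isomorphic to an open subset of affine 6-space over $F$, and choose $g_j \in \bfG(F)$ such that $g_j\iota_j \in Y^\circ$. The affine parametrization of a line through these two points is an $\cO$-point $\iota$ of $Y$ with $\iota(j) = g_j\iota_j$. Finally, $g_j$ is an isometry from $\iota_j(L)^\perp \cap H$ to $(g_j\iota_j(L))^\perp \cap H$ for the respective Springer forms. These spaces are nonzero, so $(A, \iota(j))$ matches $(A, \iota_j)$.
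\end{proof}

\begin{prop} \label{iso0}
Over a field of characteristic 0, Albert algebras with the same $f_3$, $f_5$, and $g_3$ are isomorphic.
\end{prop}

\begin{proof}
Call the algebras $J$ and $J'$. By \eqref{I.red} and \eqref{I.div}, we may assume that they are division algebras. Corollary \ref{isotopy0} gives $J' \cong J^{(u)}$ for some $u \in J$. Let $L$ be a cubic subfield of $J$ containing $u$. Then both $J$ and $J'$ are $L$-marked.

Let $C$ be the octonion algebra with norm $f_3(J)$. The field $L$ acts on itself by operators that are self-adjoint for its trace form, so $L$ embeds in $\Her_3(F, \Gamma) \subset \Her_3(C, \Gamma)$ for some $\Gamma$. By Lemma \ref{match}\eqref{match.1}, the latter algebra has an isotope that matches $J$ and an isotope that matches $J'$. These two isotopes are reduced, and by Lemma \ref{match}\eqref{match.2} both have the same $f_3$ and $f_5$ as $J$. So they are isomorphic as unmarked algebras. Thus we have one reduced algebra $A$, with the same $f_3$ and $f_5$ as $J$, and two embeddings $\iota_0$, $\iota_1$ such that
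\[
(A, \iota_0) \text{ matches } J \quad \text{and} \quad (A, \iota_1) \text{ matches } J'.
\]

Let $\iota$ be as in Lemma \ref{join}. For $y \in A$, let $w$ be the orthogonal projection of $y$ to $\iota(L \otimes \cO)^\perp$, and let $r \in L \otimes \cO$ be the value at $w$ of the Springer form of $\iota$. Each of the conditions $r(0) \ne 0$ and $r(1) \ne 0$ defines a nonempty open set of $y$'s, so we may choose $y$ such that $r$ is a unit. Fix an anisotropic vector $v$ for the Springer form $q$ of $J$ and put
\[
\ell := r/q(v) \in (L \otimes \cO)^\times.
\]
We apply Lemma \ref{match}\eqref{match.1} over $F(t)$ and at $t = 0, 1$. Over $F(t)$, it says that $(J_{F(t)})^{(\ell)}$ matches $(A_{F(t)}, \iota)$. So the invariant $f_5$ of this isotope is $f_5(A_{F(t)}) = f_5(J_{F(t)})$, and Lemma \ref{homotopy} gives
\[
J^{(\ell(0))} \cong J^{(\ell(1))}.
\]
At $t = j$, it says that $J^{(\ell(j))}$ matches $(A, \iota(j))$. By transitivity, $J^{(\ell(0))}$ matches $J$ and $J^{(\ell(1))}$ matches $J'$. These four algebras are division algebras with the same $f_3$ and $g_3$, so Theorem \ref{marked} gives $J^{(\ell(0))} \cong J$ and $J^{(\ell(1))} \cong J'$.
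\end{proof}

\section{Classification over an arbitrary field}

We now remove the hypothesis on the characteristic. Lifting torsors to characteristic 0 in order to study their invariants is a standard device, see for example \cite{Gil00}. We use three known results.

\begin{enumerate}
\renewcommand{\theenumi}{L\arabic{enumi}}
\item \label{L.hensel} If $\bfG$ is a smooth affine group scheme over a complete discrete valuation ring $R$ with residue field $F$, then $H^1(R, \bfG) \to H^1(F, \bfG)$ is bijective \cite[XXIV.8.1]{SGA3}.
\item \label{L.GS} If $\bfG$ is a reductive group scheme over a semilocal Dedekind domain $R$ with field of fractions $K$, then $H^1(R, \bfG) \to H^1(K, \bfG)$ is injective. This is due to Nisnevich and Guo \cite[Th.~1]{Guo22}.
\item \label{L.Kato} If $K$ is a complete discretely valued field of characteristic 0 with residue field $F$, there is a homomorphism $H^3(F, \ZZ/3(2)) \to H^3(K, \ZZ/3(2))$ such that
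\[
\chi \cup (a) \cup (b) \mapsto \tilde{\chi} \cup (\tilde{a}) \cup (\tilde{b}).
\]
Here $\tilde{\chi}$ is the unramified lift of $\chi \in H^1(F, \ZZ/3)$, and $\tilde{a}$, $\tilde{b}$ are any units lifting $a, b \in F^\times$. When $F$ has characteristic 3, this is due to Kato \cite{Kat82}.
\end{enumerate}

\begin{thm} \label{main}
Let $J$ and $J'$ be Albert algebras over a field $F$.
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item \label{main.iso} $J$ and $J'$ are isomorphic if and only if they have the same $f_3$, $f_5$, and $g_3$.
\item \label{main.isot} $J$ and $J'$ are isotopic if and only if they have the same $f_3$ and $g_3$.
\end{enumerate}
\end{thm}

\begin{proof}
In view of \eqref{I.isot}, only the ``if'' directions need proof. In characteristic 0, they are Proposition \ref{iso0} and Corollary \ref{isotopy0}. Otherwise, let $R$ be a Cohen ring for $F$, so $R$ is a complete discrete valuation ring with residue field $F$ whose field of fractions $K$ has characteristic 0. For a finite separable extension $E/F$, write $R_E$ for the corresponding unramified extension of $R$ and $K_E$ for its field of fractions. By \eqref{R.F4} and \eqref{L.hensel}, every Albert $E$-algebra lifts to an Albert $R_E$-algebra, uniquely up to isomorphism. Let $A$ and $A'$ be the lifts of $J$ and $J'$ to $R$. We claim that each invariant that agrees for $J$ and $J'$ also agrees for $A_K$ and $A'_K$.

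Suppose $f_i(J) = f_i(J')$, where $i = 3$ or 5. Choose a separable extension $E$ of degree dividing 9 over which both algebras are reduced. Write $J_E = \Her_3(C, \Gamma)$, and lift $C$ and $\Gamma$ to $\tilde{C}$ and $\tilde{\Gamma}$ over $R_E$. By uniqueness, $A \otimes R_E \cong \Her_3(\tilde{C}, \tilde{\Gamma})$. So, by \eqref{I.red}, $f_i(A \otimes K_E)$ comes from a regular quadratic form over $R_E$ whose reduction is $f_i(J_E)$. The same holds for $A'$. Regular quadratic forms over $R_E$ are determined by their reductions, so $f_i(A_K)$ and $f_i(A'_K)$ become isometric over $K_E$. Since $[K_E : K]$ is odd, they are isometric over $K$.

Suppose $g_3(J) = g_3(J')$. Every Albert algebra is a first or second Tits construction \cite[Th.~10]{McC70}, so there is a separable extension $E$ of degree dividing 4 over which both algebras are first Tits constructions. Write $J_E = J(D, \lambda)$. By Wedderburn's theorem, $D$ is a cyclic algebra $(\chi, a)$. The first Tits construction on the Azumaya $R_E$-algebra $(\tilde{\chi}, \tilde{a})$ and the unit $\tilde{\lambda}$ is an Albert algebra \cite[Cor.~42.15]{GPR24}. It lifts $J_E$, so it is $A \otimes R_E$. Therefore $g_3(A \otimes K_E)$ is the image of $g_3(J_E)$ under the map in \eqref{L.Kato}, and likewise for $A'$. Since $[K_E : K]$ is prime to 3, we get $g_3(A_K) = g_3(A'_K)$. The claim is proved.

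For \eqref{main.iso}, we now have $A_K \cong A'_K$. Applying \eqref{L.GS} to $\bfAut(A)$ gives $A \cong A'$, whence $J \cong J'$. For \eqref{main.isot}, $A_K$ and $A'_K$ are isotopic, so their norms are isometric by \eqref{R.E6}. Applying \eqref{L.GS} to $\bfIsom(A)$ gives $N_A \cong N_{A'}$. Hence $N_J \cong N_{J'}$, and $J$ and $J'$ are isotopic by \eqref{R.E6}.
\end{proof}

\begin{eg}[first Tits constructions]
A first Tits construction is split by an extension of degree dividing 3, so its invariants $f_3$ and $f_5$ are hyperbolic. For central simple algebras $D$, $D'$ of degree 3 and $\lambda, \lambda' \in F^\times$, the theorem therefore says that
\[
J(D, \lambda) \cong J(D', \lambda') \quad \text{if and only if} \quad [D] \cup (\lambda) = [D'] \cup (\lambda').
\]
So these algebras correspond bijectively to the symbols in $H^3(F, \ZZ/3(2))$, just as octonion algebras correspond to 3-fold Pfister forms.
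\end{eg}

\section{Groups of type \texorpdfstring{$\eff_4$}{F4} and \texorpdfstring{$\ee_6$}{E6}}

By \eqref{R.F4}, Theorem \ref{main}\eqref{main.iso} says that groups of type $\eff_4$ over a field are classified by $f_3$, $f_5$, and $g_3$. It also answers, for these groups, another question from \cite{Ser95}.

\begin{cor} \label{coprime}
Let $\bfG$ be a group of type $\eff_4$ over a field $F$, and let $E_1, \ldots, E_r$ be finite extensions of $F$ whose degrees have greatest common divisor 1. Then
\[
H^1(F, \bfG) \to \prod\nolimits_i H^1(E_i, \bfG)
\]
is injective. In particular, a $\bfG$-torsor with a zero-cycle of degree 1 has an $F$-point.
\end{cor}

\begin{proof}
Suppose two Albert algebras become isomorphic over each $E_i$. Some $E_i$ has odd degree, so they have the same $f_3$ and $f_5$. Some $E_i$ has degree prime to 3, so they have the same $g_3$.
\end{proof}

\begin{cor} \label{E6}
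For Albert algebras $J$ and $J'$ over a field, the following are equivalent:
\begin{enumerate}
\item $J$ and $J'$ have the same $f_3$ and $g_3$.
\item The cubic forms $N_J$ and $N_{J'}$ are isometric.
\item The groups $\bfIsom(J)$ and $\bfIsom(J')$ of type $\ee_6$ are isomorphic.
\end{enumerate}
\end{cor}

\begin{proof}
Each statement is equivalent to $J$ and $J'$ being isotopic: the first by Theorem \ref{main}\eqref{main.isot}, and the other two by \cite[\S15]{GPR23}.
\end{proof}

Finally, the classification passes from fields to rings wherever the Grothendieck--Serre conjecture is available.

\begin{cor} \label{rings}
Let $R$ be a semilocal Dedekind domain or a regular local ring containing a field, and let $K$ be its field of fractions. Albert $R$-algebras $J$ and $J'$ are isomorphic (resp., isotopic) if and only if $J_K$ and $J'_K$ have the same $f_3$, $f_5$, and $g_3$ (resp., the same $f_3$ and $g_3$).
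\end{cor}

\begin{proof}
A torsor under a reductive $R$-group scheme is trivial if it is trivial over $K$, by \eqref{L.GS} in the first case and by \cite{FP15, Pan20} in the second. Apply this to $\bfAut(J)$ and $\bfIsom(J)$, and use Theorem \ref{main} together with \eqref{R.F4} and \eqref{R.E6}.
\end{proof}

\end{document}
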